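# Mazur's growth number conjecture at inert supersingular primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ be an elliptic curve with good supersingular reduction at $p\ge5$, and let $K$ be an imaginary quadratic field in which $p$ is inert. We prove that the Mordell–Weil group of $E$ is finitely generated over every $\mathbb Z_p$-extension of $K$ other than the anticyclotomic one, as Mazur's growth number conjecture predicts. The main step is a local transversality theorem for Bloch–Kato subgroups. It holds in every $\mathbb Z_p$-extension inside the Lubin–Tate tower of $\mathbb Q_{p^2}$, except for the two that carry the plus/minus theories of Kobayashi and Rubin.

## 1. Introduction

Throughout, $p\ge5$ is a prime and $K$ is an imaginary quadratic field in which $p$ is inert. The $\mathbb Z_p$-extensions of $K$ are parametrized by $\mathbb P^1(\mathbb Q_p)$. Two of them, $K_{\rm cyc}$ and $K_{\rm ac}$, are Galois over $\mathbb Q$. Let $E/\mathbb Q$ be an elliptic curve with good supersingular reduction at $p$. We put no condition on its rank, conductor, Galois image or Tate–Shafarevich group.

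Our aim is to show that $E(K_\infty)$ is finitely generated for each $\mathbb Z_p$-extension $K_\infty\ne K_{\rm ac}$. Away from $K_{\rm cyc}$, the proof uses neither modularity nor $L$-functions.

### 1.1. Previous works

#### 1.1.1. The cyclotomic and anticyclotomic towers

The group $E(K_{\rm cyc})$ is finitely generated, by Kato [Kat, Theorem 14.4] and Rohrlich [Roh]. The rank over $K_{\rm ac}$ can be infinite. It is finite if $E$ has no CM, its conductor is prime to the discriminant of $K$, and the root number of $E/K$ is $+1$. This follows from the non-vanishing theorem of Cornut–Vatsal [CV] and the rank zero theorem of Nekovář [Nek].

#### 1.1.2. The other towers: CM curves and ordinary primes

If $E$ has CM by $K$, its rank is bounded in every $K_\infty\ne K_{\rm ac}$, by work of Greenberg, Rohrlich and Rubin; see [Gre]. For non-CM curves at ordinary primes, Gajek-Leonard–Hatley–Kundu–Lei [GHKL] and Kundu–Lei [KL] obtain this conclusion when the Selmer corank over $K$ is at most one, under further hypotheses. The preprint [VO] also states a finite generation result at ordinary primes.

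#### 1.1.3. The other towers: supersingular primes

When $p$ splits in $K$, Kobayashi's plus/minus theory [Kob] extends to other $\mathbb Z_p$-extensions [IP]. Signed Selmer groups then give the partial results of [LS], [GHKL] and [KMS]. In particular, [GHKL] proves boundedness in all towers when the Selmer group over $K$ is finite, under a ramification hypothesis. Kundu and Lei [KL] note that their methods reach neither positive rank at supersingular primes nor corank above one.

When $p$ is inert, a plus/minus theory exists over $K_{\rm ac}$, by Rubin [Rub] and Burungale–Kobayashi–Ota [BKO]. Theorem 1.4 below shows that there is no such theory outside $K_{\rm cyc}$ and $K_{\rm ac}$.

| | Reduction at $p$ | $p$ in $K$ | Main restriction |
|---|---|---|---|
| [Gre] | any | any | CM by $K$ |
| [GHKL], [KL] | ordinary | unramified | Selmer corank $\le1$ |
| [GHKL] | supersingular | split | Selmer corank $0$ |
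| This paper | supersingular | inert | none |

*Table 1. Boundedness of the rank in all towers other than $K_{\rm ac}$.*

### 1.2. This paper: the strategy

**Step 1.** We cut the Fargues–Fontaine curve into two arcs. Over an outer annulus of the character disc, this splits local Iwasawa cohomology into two line bundles with bounded projectors. They interpolate the Bloch–Kato lines at characters of order $p^n$, according to the parity of $n$.

**Step 2.** We continue both bundles into the disc by an explicit functional, modelled on Euler's beta integral. This functional has infinitely many poles.

**Step 3.** The two bundles meet at these poles. Together with a uniqueness criterion, this excludes any bilinear relation between them over the Iwasawa algebra.

**Step 4.** Poitou–Tate duality shows that unbounded rank would produce such a relation.

The estimates in Steps 1 and 2 are explicit forms of the decompletion method of Tate, Sen and Cherbonnier–Colmez [Tat, Sen, CC]. A related use of Lubin–Tate periods, for the anticyclotomic tower, appears in [Wei].

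### 1.3. The setting

Let $F=\mathbb Q_{p^2}$, with ring of integers $\mathcal O$, residue field $k$ of order $q=p^2$, and conjugation $y\mapsto\bar y$. Fix $\pi\in\{p,-p\}$. Let $\psi_1:G_F\to\mathcal O^\times$ be the Lubin–Tate character of $\pi$, and put $\psi_2=\bar\psi_1$. The letter $\psi$ denotes either of them.

For $a\in\mathcal O^\times$, the surjection
$$\ell=a\log\psi_1+\bar a\log\psi_2:G_F\longrightarrow p\mathbb Z_p$$
cuts out a totally ramified $\mathbb Z_p$-extension $L/F$. Let $\Gamma$ be its Galois group and $\gamma$ the generator with $\ell(\gamma)=p$. The following hypothesis excludes exactly the cyclotomic and anticyclotomic extensions.

**(Gen)** $\bar a\ne\pm a$.

Put $\Lambda=\mathcal O[[\Gamma]]=\mathcal O[[T]]$, with $\gamma=1+T$. Let $\chi:G_F\to\Gamma\to\Lambda^\times$ send $\gamma$ to $(1+T)^{-1}$, and set
$$H(\psi)=H^1(G_F,\Lambda(\psi\chi)).$$
The reduction of $\psi$ is neither trivial nor cyclotomic. Hence $H(\psi)$ is free of rank two and commutes with specialization. It also commutes with base change to affinoids of the open disc [Pot, §1].

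For a character $\xi$ of $\Gamma$ of finite order, let $H^1_s(\psi\xi)$ be the quotient of $H^1(G_F,F(\xi)(\psi\xi))$ by its Bloch–Kato subspace $H^1_f$. Both $H^1_f$ and $H^1_s$ are lines over the field of values $F(\xi)$.

Globally, we consider elliptic curves $E/K$ with the following property.

**(SS)** $E$ has good reduction at $p$, and the Frobenius endomorphism of its reduction over $k$ is $\pi$.

A curve over $\mathbb Q$ with good supersingular reduction at $p$ satisfies (SS) with $\pi=-p$.

### 1.4. Conjectures and results

Mazur [Maz, §18] made the following conjecture for ordinary primes, and Lei–Sprung [LS] extended it to supersingular primes. We use the formulation of [GHKL] and [KMS].

**Conjecture 1.1.** *Let $E/\mathbb Q$ have good reduction at $p$, and let $K$ be any imaginary quadratic field by which $E$ has no CM. The rank of $E$ is bounded along every $\mathbb Z_p$-extension of $K$, unless the extension is $K_{\rm ac}$ and the root number of $E/K$ is $-1$.*

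**Theorem 1.2** (Corollary 5.4, the growth number conjecture at inert supersingular primes). *Let $E/\mathbb Q$ have good supersingular reduction at a prime $p\ge5$ that is inert in $K$. Then $E(K_\infty)$ is finitely generated for every $\mathbb Z_p$-extension $K_\infty\ne K_{\rm ac}$ of $K$.*

The remaining clause of the conjecture concerns the single tower $K_{\rm ac}$, for which see §1.1.1.

The argument also applies to curves that do not descend to $\mathbb Q$. Write $K_n$ for the layers of $K_\infty$, and let $S$ consist of $p$, $\infty$ and the bad primes. Put $\mathbf H^i=\varprojlim_nH^i(G_{K_n,S},T_pE)$.

**Theorem 1.3** (Theorem 5.3). *Let $E/K$ satisfy (SS), and let $K_\infty\notin\{K_{\rm cyc},K_{\rm ac}\}$.*

*i) The group $E(K_\infty)$ is finitely generated.*

*ii) If $c$ is the rank of $\mathbf H^2$ over the Iwasawa algebra, then $\operatorname{corank}\operatorname{Sel}_{p^\infty}(E/K_n)=cp^n+O(1)$.*

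Both theorems rest on a local result.

**Theorem 1.4** (Theorem 4.4, local transversality). *Assume (Gen). A nonzero element of $H(\psi_1)\otimes_\Lambda H(\psi_2)$ has nonzero image in $H^1_s(\psi_1\xi)\otimes H^1_s(\psi_2\xi)$ for all but finitely many $\xi$.*

Applying this to $z\otimes\bar z$, we see that a nonzero class $z\in H(\psi_1)$ lies in $H^1_f$ at only finitely many $\xi$. The signed classes of Kobayashi and Rubin show that (Gen) cannot be dropped.

**Remark 1.5.** We prove nothing at ordinary primes, or at primes that split or ramify in $K$. For Selmer coranks, Theorem 1.3(ii) only reduces boundedness to the weak Leopoldt conjecture $c=0$. That conjecture holds if the fine Selmer group of $E/K$ is finite. By Theorem 1.3, it also holds if the $p$-primary Tate–Shafarevich groups over infinitely many $K_n$ are finite.

### 1.5. Layout

Sections 2 to 5 carry out Steps 1 to 4 in order. Appendix A contains an estimate in characteristic $p$. Appendix B contains the uniqueness criterion.

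### 1.6. Notation

We write $C=\mathbb C_p$, with tilt $C^\flat$, and normalize $v(p)=v^\flat(p^\flat)=1$. All cohomology is continuous, $\partial$ is the coboundary, and intervals are closed with rational endpoints. Conjugation acts on power series through their coefficients. We put
$$\delta=\frac1p+\frac1{p-1}\le\frac9{20},\qquad r_0=\frac{p-1}{2p}\ge\frac25,\qquad r_1=\frac{11}{10}.$$

Let $\mathbb D$, $\mathbb S$ and $\mathbb A$ be the loci $v(T)\ge\frac12$, $v(T)=\frac12$ and $0<v(T)\le\frac12$. We write $R_{\mathbb D}$ and $R_{\mathbb S}$ for the affinoid $F$-algebras of the first two, and $R_\Theta$ for that of the annulus $v(T)\in\Theta$.

A surjection of Banach spaces over $F$ has a bounded linear section. Exact sequences of Banach spaces therefore stay exact after $\widehat\otimes R$, with sections whose norms do not depend on $R$.

## 2. Construction of the signed line bundles

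In this section we interpolate the Bloch–Kato lines over $\mathbb A$. Hypothesis (Gen) is not needed yet.

### 2.1. Period rings

For $r>0$ put $v_r(\sum p^n[y_n])=\inf_n(n+rv^\flat(y_n))$ and $|\cdot|_r=p^{-v_r}$. For an interval $J$, let $B_J$ be the completion of $W(\mathcal O_{C^\flat})[1/p,1/[p^\flat]]$ for the norms $|\cdot|_r$ with $r\in J$. Write $B_r=B_{[r,r]}$, and let $B_{J,L}$ be the analogous ring for $\widehat L^\flat$. Frobenius is a conjugate-linear isomorphism $\varphi:B_{pJ}\to B_J$.

We use the following facts. The first three are in [FF, Chapters 2, 7 and 8].

**(B1)** We have $B_J^{G_L}=B_{J,L}$ and $H^1(G_L,B_J)=0$. Put $D=\gamma-1$. Then $H^0$ and $H^1$ of $G_F$ on $B_J\widehat\otimes R(\chi)$ are the kernel and cokernel of $D-T$ on $B_{J,L}\widehat\otimes R$.

**(B2)** For $r\le r'\le r''$, the following sequences are exact:
$$0\to F\to B_{[r,qr]}\xrightarrow{1-\varphi^2}B_r\to0,$$
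$$0\to B_{[r,r'']}\to B_{[r,r']}\oplus B_{[r',r'']}\to B_{r'}\to0.$$

**(B3)** The ring $B_J$ is a principal ideal domain. If $p^j\in J$, the map $\theta_j=\theta\circ\varphi^j:B_J\to C$ is surjective, and the completion at its kernel is $B_{\rm dR}^+$. This map is $F$-linear for even $j$ and conjugate-linear for odd $j$.

**(B4)** Take the Lubin–Tate group with $[\pi](Y)=\pi Y+Y^q$. A generator of its Tate module gives $\varpi\in\mathcal O_{C^\flat}$ with $v^\flat(\varpi)=1/(q-1)$. By [Col, §9], $\varpi$ has a lift $Z\in W(\mathcal O_{C^\flat})$ such that $\varphi^2Z=[\pi](Z)$, $gZ=[\psi_1(g)](Z)$, and $\theta(Z)$ is a nonzero $\pi$-torsion point. Put
$$t_1=Z\prod_{n\ge0}\Big(1+\frac{[\pi^n](Z)^{q-1}}\pi\Big),\qquad t_2=\varphi(t_1).$$
Then $gt_i=\psi_i(g)t_i$. The zeros of $t_i$ are simple, and they are the kernels of the $\theta_j$ with $j\not\equiv i\pmod2$. We write $t_\psi$ for $t_i$ when $\psi=\psi_i$.

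**(B5)** By [Win], $\widehat L^\flat$ is the completed perfection of the field of norms $k((X))$, where $v^\flat(X)=1$. Since $\ell$ maps $\psi_1^{-1}(1+p^n\mathcal O)$ onto $p^n\mathbb Z_p$, the upper ramification breaks of $L/F$ are $1,2,\dots$. The first two lower breaks are therefore $1$ and $p+1$, so that
$$v^\flat(\gamma X/X-1)=1,\qquad v^\flat(\gamma^pX/X-1)=p+1.$$

It follows that $B_{J,L}$ consists of the convergent series $\sum_{j\in\mathbb Z[1/p]}c_j[X^j]$ with $c_j\in F$. On such a series, $v_r=\min_j(v(c_j)+jr)$. Let $P$ be the projection onto the terms with $j\in\mathbb Z$, and put $Q=1-P$.

### 2.2. The spectrum of $\gamma$

**Lemma 2.1.** *For $r\in J$, the operator norms on $B_{J,L}$ satisfy*
$$\|D\|_r\le1,\qquad\|DP\|_r\le p^{-\min(1,r)},\qquad\|QDP\|_r\le p^{-1}.$$
*If $\delta r<1$ on $J$, then $QDQ$ is invertible on $QB_{J,L}$, and its inverse has norm at most $p^{\delta r}$.*

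*Proof.* In the basis $[X^j]$, the matrix of $D$ has entries in $\mathcal O$ and does not lower exponents. Modulo $p$ it is the matrix of $\gamma-1$ on $\widehat L^\flat$. That operator preserves $k((X))$ and raises valuations there by at least one. This gives the three bounds.

By Proposition A.1, the reduction of $QDQ$ has an inverse that lowers exponents by at most $\delta$. Let $U$ be the Teichmüller lift of its matrix, so that $\|U\|_r\le p^{\delta r}$. The matrices $(QDQ)U-1$ and $U(QDQ)-1$ are divisible by $p$ and lower exponents by at most $\delta$. Their norms are thus at most $p^{\delta r-1}<1$. ∎

**Definition 2.2.**

i) A pair $(r,\nu)$ with $0<\nu\le\frac12$ is *regular* if $p^n<r/\nu<p^n/\delta$ for some $n\in\mathbb Z$. These ranges are disjoint, since $1/\delta<p-1$.

ii) Once $R$ and $\psi$ are fixed, we put $\mathsf H^i(J)=H^i(G_F,B_J\widehat\otimes R(\psi\chi))$.

**Proposition 2.3.** *Let $R=R_\Theta$, and suppose that every pair in $J\times\Theta$ is regular. Then $D-T$ is invertible on $B_{J,L}\widehat\otimes R$, with inverse of norm at most $p$. Moreover, $\mathsf H^0(J)=\mathsf H^1(J)=0$.*

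*Proof.* Applying a power of $\varphi$, we may assume $n=0$, so that $\delta r<\nu<r$. We estimate in the Gauss norm at each $(r,\nu)$.

By Lemma 2.1, the block $PDP-T$ has an inverse of norm $p^\nu$. The block $QDQ-T$ has an inverse of norm at most $p^{\delta r}$. The triangular operator $D-T-QDP$ therefore has an inverse of norm at most $p^{\nu+\delta r}<p$. As $\|QDP\|_r\le p^{-1}$, the first assertion follows.

Multiplication by $t_\psi$ embeds $B_J\widehat\otimes R(\psi\chi)$ equivariantly into $B_J\widehat\otimes R(\chi)$. The latter has no $H^0$ or $H^1$, by (B1). The cokernel is $0$ or $C\widehat\otimes R(\chi)$. It has no invariants, because $\chi$ has nonzero Sen weight at a dense set of points of $R$; see [Tat, Sen]. The long exact sequence gives the second assertion. ∎

### 2.3. The splitting

**Theorem 2.4.** *The vector bundle on $\mathbb A$ attached to $H(\psi)$ is a direct sum of two line bundles $\mathcal L_n(\psi)$, indexed by $n\in\mathbb Z/2$, with the following properties.*

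*i) In a $\Lambda$-basis of $H(\psi)$, the two projectors have bounded entries.*

*ii) If $\xi$ has order $p^m>1$, the fibre of $\mathcal L_{m+i-1}(\psi_i)$ at $\xi$ is $H^1_f$.*

*iii) Conjugation carries $\mathcal L_n(\psi)$ to $\mathcal L_{n+1}(\bar\psi)$.*

*iv) Over $R=R_{\mathbb S}$, the bundle $\mathcal L_1(\psi)$ maps to zero in $\mathsf H^1([r_0,r_0])$.*

*Proof.* Let $\Theta\subset(0,\frac12]$ be short enough that some $\rho\notin p^{\mathbb Z}$ satisfies $1<\rho/\nu<1/\delta$ for all $\nu\in\Theta$. Put $R=R_\Theta$ and $\rho_n=p^n\rho$, and define
$$\mathcal L_n=\ker\big(H(\psi)\otimes R\to\mathsf H^1([\rho_n,\rho_{n+1}])\big).$$
By (B2) and Proposition 2.3,
$$H(\psi)\otimes R\cong\mathsf H^1([\rho_n,\rho_{n+2}])\cong\mathsf H^1([\rho_n,\rho_{n+1}])\oplus\mathsf H^1([\rho_{n+1},\rho_{n+2}]).$$
Thus $H(\psi)\otimes R=\mathcal L_n\oplus\mathcal L_{n+1}$. The map $\varphi$, combined with conjugation on $R$, gives (iii). Applying it twice gives $\mathcal L_{n+2}=\mathcal L_n$.

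If $\rho'>\rho$ is a second choice, then $[\rho_n,\rho'_n]\times\Theta$ is regular. By (B2), both choices give the kernel of the map to $\mathsf H^1([\rho_n,\rho'_{n+1}])$. The construction is also compatible with shrinking $\Theta$. The decompositions therefore glue over $\mathbb A$.

A radius $r$ with $r/\nu=(p-1)p^n$ for some $\nu\in\Theta$ lies in $[\rho_n,\rho_{n+1}]$. Taking $r=r_0$, $\nu=\frac12$ and $n=-1$ proves (iv).

For (ii), the point $\xi$ has $\nu=1/((p-1)p^{m-1})$. So the radius $p^i$ lies in $[\rho_n,\rho_{n+1}]$ with $n=m+i-1$. Put $W=F(\xi)(\psi_i\xi)$. The fibre of $\mathcal L_n$ at $\xi$ then dies in $H^1(G_F,C\otimes_{F,\theta_i}W)$.

Since $\theta_i(t_i)\ne0$, this coefficient module is the weight zero summand of $C\otimes_{\mathbb Q_p}W$. The other summand has weight one and no cohomology. The fibre is thus contained in the kernel of the dual exponential, which is the line $H^1_g=H^1_f$. Both parities of $n$ occur as $m$ varies, so both summands have rank at most one. Hence both have rank one, and (ii) follows.

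For (i), cover $[\frac1{2p},\frac12]$ by finitely many intervals $\Theta$ as above. The intervals $p^{-j}\Theta$ with $j\ge0$ cover $(0,\frac12]$. On $p^{-j}\Theta$ we may use the same three radii $\rho_0,\rho_1,\rho_2$, at worst exchanging the two summands. It suffices to bound the projectors in terms of these radii alone.

Let $z$ be a $\Lambda$-valued cocycle. As $t_\psi$ is a unit in $B_{\rho_n}$, (B1) and Proposition 2.3 give $z=\partial b_n$ in $B_{\rho_n}\widehat\otimes R(\psi\chi)$ for $n=0,1$, with $b_n$ bounded independently of $R$. By (B2), the map
$$B_{[\rho_0,\rho_1]}\oplus B_{[\rho_1,\rho_2]}\to B_{\rho_0}\oplus B_{\rho_1},\qquad(e,e')\mapsto(e-\varphi^2e',\,e-e')$$
is surjective with kernel $F$. Lift $(b_0,b_1)$ to a bounded pair $(e,e')$.

Then $(z-\partial e,-\partial e')$ lies in the kernel, so it is a bounded cocycle $z'$ with values in $R(\psi\chi)$. It is a coboundary on $[\rho_1,\rho_2]$, and $z-z'$ is a coboundary on $[\rho_0,\rho_1]$. Hence $z'$ represents one component of $z$. A fixed power of $p$ makes $z'$ integral at every classical point, so its coordinates are bounded. ∎

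## 3. Lubin–Tate periods and the Mellin functional

From now on we assume (Gen). Our task is to give a formula for the signed bundles that extends into $\mathbb D$. Put $I=[r_0,r_1]$ and
$$\alpha=\frac{a+p\bar a}{q-1}\in\mathcal O^\times,\qquad\beta=\alpha+a=p\bar\alpha.$$
The element $\bar\alpha/\alpha$ has norm one, and (Gen) says that it is not $\pm1$. Therefore
$$\bar\alpha/\alpha,\quad\beta/\alpha,\quad a/\alpha\ \notin\ \mathbb Q_p.\tag{3.1}$$

### 3.1. A coordinate

Call $u\in B_I$ *small* if $v_r(u)>\max(0,1-r)+\frac1{p-1}$ for all $r\in I$. For example, $p$ is small.

Let $\mathcal X$ be the set of units $y\in B_I$ with $v_r(y)=r-1$ on $I$. For $y\in\mathcal X$, write $y'\sim y$ if $y'=y(1+(1-y)u)$ with $u$ small. In that case $1-y'=(1-y)(1-yu)$, and we put
$$\tau(y',y)=\alpha\log\frac{y'}y+a\log\frac{1-y'}{1-y}.$$
These two formulas show that $\sim$ is an equivalence relation on $\mathcal X$. They also show that $\tau$ is additive and $G_F$-equivariant.

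**Lemma 3.1.** *For $y\in\mathcal X$ and small $h$, there is a unique $y'\sim y$ with $\tau(y',y)=h$.*

*Proof.* We have
$$\tau=(\alpha-\beta y)u+\sum_{n\ge2}(-1)^{n-1}\big(\alpha(1-y)^n+a(-y)^n\big)\frac{u^n}n.$$
Fix $r$ and put $M=\max(1,|y|_r)$. Since $|\beta y|_r<1$, the element $\alpha-\beta y$ is a unit of norm one. The bracket has leading term $\beta(-y)^n$, so its norm is at most $M^{n-1}$. For small $u$ we have $M|u|_r<p^{-1/(p-1)}$, so the sum over $n\ge2$ is a contraction in $u$. The lemma follows by successive approximation. ∎

**Proposition 3.2.** *There is $x\in\mathcal X\cap B_{I,L}$ with $\gamma x\sim x$ and $\tau(\gamma x,x)=p$. It has the form $x=\omega p^{-1}[X](1+\varepsilon)$, where $\omega\in\mathcal O^\times$ and $|\varepsilon|_r<1$ on $I$.*

*Proof.* Put $x_0=-Z^{q-1}/\pi$. Since $Z\equiv[\varpi]\pmod p$, this element lies in $\mathcal X$ and has the stated form. We claim that
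$$t_1=Z(1-x_0)e^{h_1},\qquad t_2=Z^pe^{h_2},\tag{3.2}$$
with $h_1$ and $h_2$ small.

For $n\ge1$ we have $v_r([\pi^n](Z))\ge\min(1,r)$. So the corresponding factors of $t_1$ differ from $1$ by elements of valuation at least $\frac25(q-1)-1\ge1$.

Next, $\varphi Z\equiv Z^p\pmod p$, which gives
$$v_r(\varphi Z/Z^p-1)\ge1-\frac{pr}{q-1}\ge1-\frac{5r}{24}.$$
On $I$ this exceeds $\max(0,1-r)+\frac14$. The other factors of $t_2$ differ from $1$ by elements of valuation at least $pr-1\ge1$. Taking logarithms proves (3.2).

Let $g\in G_F$ and write $\psi_1(g)=\zeta(1+\pi b)$ with $\zeta^{q-1}=1$. We have $[\zeta](Y)=\zeta Y$ and $[\pi](Z)=\pi Z(1-x_0)$. Hence $gx_0/x_0\in1+\pi(1-x_0)\mathcal O[[Z]]$, and so $gx_0\sim x_0$.

Apply $g$ to the $(q-1)$-st powers of (3.2) and take logarithms. With $h=ah_1+\bar ah_2$, we obtain
$$\ell(g)=\tau(gx_0,x_0)+gh-h.$$
Use Lemma 3.1 to define $x\sim x_0$ by $\tau(x,x_0)=h$. Then $\tau(gx,x)=\ell(g)$ for all $g$. By uniqueness, $G_L$ fixes $x$. ∎

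For $J\subset I$, let $N_J\subset B_{J,L}$ be the closed span of the $x^n$ with $n\in\mathbb Z$. By the form of $x$, these elements and the $[X^j]$ with $j\notin\mathbb Z$ are an orthogonal basis for every $|\cdot|_r$. In particular, $B_{J,L}=N_J\oplus QB_{J,L}$. Define a derivation of $N_J$ and a coordinate $s$ on $\mathbb D$ by
$$\nabla=\frac{x(1-x)}{\alpha-\beta x}\frac d{dx},\qquad1+T=e^{ps}.$$
Thus $\mathbb D$ is the disc $v(s)\ge-\frac12$.

**Proposition 3.3.** *Let $J\subset I$.*

*i) The element $\gamma$ acts on $N_J$ as $\exp(p\nabla)$.*

*ii) Let $R$ be $R_{\mathbb D}$, $R_{\mathbb S}$, or the residue field of an $F$-point of $\mathbb D$. Then*
$$H^1(G_F,B_J\widehat\otimes R(\chi))=(N_J\widehat\otimes R)/(\nabla-s).$$

*Proof.* i) Put $M=\max(1,|x|_r)$. Then $\|\nabla\|_r\le M$, and by induction $\nabla^nx=x(1-x)w_n$ with $|w_n|_r\le M^{n-1}$. For $b\in p\mathcal O$, the operator $\exp(b\nabla)$ is therefore a ring automorphism, and $x_b=\exp(b\nabla)x$ satisfies $x_b\sim x$. We have
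$$\frac d{db}\tau(x_b,x)=\exp(b\nabla)\Big(\alpha\frac{\nabla x}x-a\frac{\nabla x}{1-x}\Big)=1.$$
So $\tau(x_p,x)=p$, and $x_p=\gamma x$ by Lemma 3.1.

ii) On $I$ we have $2\delta r<\min(1,r)$, because $2\delta\le\frac9{10}$ and $r\le\frac{11}{10}$. By (i), $D$ has norm at most $p^{-\min(1,r)}$ on $N_J$. For $f\in N_J$, the identity $QDQf=QDf-QDPf$ and Lemma 2.1 give
$$|Qf|_r\le p^{\delta r-\min(1,r)}|f|_r.$$
Let $Q'$ be the projection onto $QB_{J,L}$ along $N_J$. It follows that $\|Q'-Q\|_r<p^{-\delta r}$.

Hence $Q'DQ$, which is the action of $D$ on $B_{J,L}/N_J$, has an inverse of norm at most $p^{\delta r}<p^{1/2}$. So $D-T$ is invertible on $(B_{J,L}/N_J)\widehat\otimes R$. On $N_J\widehat\otimes R$, the operator $D-T=e^{p\nabla}-e^{ps}$ is $\nabla-s$ times an invertible operator that commutes with it. We conclude by (B1). ∎

### 3.2. The functional

Define rational functions of $s$ by $m_0=1$ and, for $n\ge1$,
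$$m_n=\frac\alpha\beta\prod_{i=1}^{n-1}\frac{i-\alpha s}{i-\beta s},\qquad m_{-n}=\prod_{i=1}^n\frac{i+\beta s}{i+\alpha s}.$$
They satisfy
$$(n-\alpha s)m_n=(n-\beta s)m_{n+1}\qquad(n\in\mathbb Z).\tag{3.3}$$
The elements $e_n=x^n/(\alpha-\beta x)$ are an orthogonal basis of $N_J$, and
$$(\nabla-s)x^n=(n-\alpha s)e_n-(n-\beta s)e_{n+1}.\tag{3.4}$$

Put $s_j=-j/\alpha$ for $j\ge1$. Let $\mathcal B$ be the ring of series defined in Appendix B. Let $\mathcal A\subset\mathcal B$ consist of the series whose poles are simple and lie among the points $s_j$ and $j/\bar\alpha$, with $j\ge1$. The elements of the conjugate space $\bar{\mathcal A}$ have no pole at any $s_j$.

**Proposition 3.4.** *The assignment $e_n\mapsto m_n$ extends to compatible linear maps*
$$(N_I\widehat\otimes R_{\mathbb D})/(\nabla-s)\to\mathcal A,\qquad(N_{[r_0,r_0]}\widehat\otimes R_{\mathbb S})/(\nabla-s)\to R_{\mathbb S}.$$

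*Proof.* By (3.3) and (3.4), only convergence needs to be checked.

On $\mathbb S$ we have $v(i\pm\alpha s)=-\frac12$. Also $v(i\pm\beta s)$ equals $\frac12$ if $p\mid i$, and equals $0$ otherwise. Hence $|m_n|_{\mathbb S}\le p\,|x^n|_{r_0}$ for all $n\in\mathbb Z$. This gives the second map.

Let $n\ge1$. The poles of $m_n$ in $\mathbb D$ are among the $j/\bar\alpha$ with $1\le j\le n$. Since $|i!\,(n-i)!|\ge|n!|\ge p^{-n/(p-1)}$, the residues have absolute value at most $p^{2+n/4}$. On the other hand, $|x^n|_{r_0}\ge p^{n/2}$.

The poles of $m_{-n}$ are $s_1,\dots,s_n$. At each of them the numerator is divisible by $p^{\lfloor n/p\rfloor}$. So the residues have absolute value at most $p^{1+n/(p(p-1))}\le p^{1+n/20}$. On the other hand, $|x^{-n}|_{r_1}=p^{n/10}$.

The holomorphic part of each $m_n$ is bounded by its residues and by $|m_n|_{\mathbb S}$. We thus get a bounded map from $N_I$ to the Banach $R_{\mathbb D}$-module of series in $\mathcal A$ whose $j$-th residues are $O(p^{-j/20})$. ∎

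**Definition 3.5.**

i) The *Mellin functional* $\lambda:H(\psi)\to\mathcal A$ sends $z$ to the image of $t_\psi z\in H^1(G_F,B_I\widehat\otimes R_{\mathbb D}(\chi))$ under Propositions 3.3 and 3.4.

ii) We define $\bar\lambda:H(\psi)\to\bar{\mathcal A}$ by $\bar\lambda(z)=\overline{\lambda(\bar z)}$.

Both maps are $\Lambda$-linear. Proposition 3.4 and Theorem 2.4(iii), (iv) give the following.

**Corollary 3.6.** *Over $\mathbb S$, the functional $\lambda$ kills $\mathcal L_1(\psi)$, and $\bar\lambda$ kills $\mathcal L_0(\psi)$.*

## 4. Local transversality

We first show that the kernels of $\lambda$ and $\bar\lambda$ meet at every $s_j$. We then deduce Theorem 1.4.

### 4.1. The fibres at the poles

Fix $j\ge1$. Let $\eta=\psi\exp(-s_j\ell)$ be the specialization of $\psi\chi$ at $s_j$. Both $\operatorname{Res}_{s_j}\lambda$ and $\bar\lambda(\cdot)(s_j)$ are linear forms on the plane $H^1(G_F,F(\eta))$.

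**Proposition 4.1.** *The form $\operatorname{Res}_{s_j}\lambda$ is nonzero, and $\bar\lambda(\cdot)(s_j)$ is a multiple of it.*

*Proof.* We construct a nonzero class killed by both forms.

We have $v_{r_1}(x)=\frac1{10}$, so $v_{r_1}(\log(1-x))\ge\min_{i\ge0}(p^i/10-i)\ge-\frac12$. As $v(\beta/\alpha)=1$, the expression
$$w=\frac x{1-x}\exp\Big(\frac\beta\alpha\log(1-x)\Big)$$
defines a unit of $N_{[r_1,r_1]}$. It satisfies $\nabla w=w/\alpha$. By Proposition 3.3(i), the unit $b=t_\psi^{-1}w^{-j}$ is invariant in $B_{r_1}(\eta)$. With Fontaine's element $t$, the unit $b^*=t^{-1}b^{-1}$ is invariant in $B_{r_1}(\eta^{-1}(1))$.

Let $\Delta$ denote the connecting maps of the first sequence in (B2), taken at $r=r_1$. Put
$$\kappa=\Delta b\in H^1(G_F,F(\eta)),\qquad\kappa^*=\Delta b^*\in H^1(G_F,F(\eta^{-1}(1))).$$
By (B3), the ring $B_{[r_1,qr_1]}$ embeds $F$-linearly into $B_{\rm dR}^+$ through $\theta_2$. The Sen weight of $\eta$ at the identity embedding lies in $ja/\alpha+\mathbb Z$, so by (3.1) it is not an integer. By Tate and Sen, neither $B_{[r_1,qr_1]}(\eta)$ nor $B_{[r_1,qr_1]}(\eta^{-1}(1))$ has nonzero invariants. Therefore $\kappa\ne0$ and $\kappa^*\ne0$.

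Consider the linear form
$$H^1(G_F,B_{r_1}(\eta))\to H^2(G_F,F(1))=F,\qquad y\mapsto\Delta(y\cup b^*).$$
On $H^1(G_F,F(\eta))$ it is, up to sign, cup product with $\kappa^*$. It is nonzero there by local duality. It kills $\kappa$, since $\kappa$ dies in the cohomology of $B_{[r_1,qr_1]}(\eta)$.

Through $t_\psi$ and Proposition 3.3, this form induces a nonzero form on $N_I$ that kills $(\nabla-s_j)N_I$. The induced form is continuous, because $\Delta$ can be computed with a bounded section. By (3.4), the values $\mu_n$ of any such form on the $e_n$ satisfy
$$(n+j)\mu_n=(n+j\beta/\alpha)\mu_{n+1}.$$
The coefficient on the right never vanishes, by (3.1). So $\mu_n=0$ for $n>-j$, and $\mu_{-j}$ determines the remaining values. Such a form is therefore unique up to a scalar.

The form $e_n\mapsto\operatorname{Res}_{s_j}m_n$ is of this kind, and it is nonzero on $e_{-j}$. We conclude that $\operatorname{Res}_{s_j}\lambda$ is nonzero, with kernel $F\kappa$.

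Finally, $pI\subset[r_1,qr_1]$, so $\kappa$ dies in $H^1(G_F,B_{pI}(\eta))$. Applying $\varphi$, we see that $\bar\kappa$ dies in $H^1(G_F,B_I(\bar\eta))$. The value of $\lambda$ at $\bar s_j$, which is not a pole, factors through this group. Hence $\bar\lambda(\cdot)(s_j)$ kills $\kappa$. ∎

### 4.2. Absence of bilinear relations

Fix a basis $z_1,z_2$ of $H(\psi)$. For $\Lambda$-linear maps $f,g:H(\psi)\to\mathcal B$, put
$$f\wedge g=f(z_1)g(z_2)-f(z_2)g(z_1).$$
By Lemma B.1, $\mathcal B$ is a subring of the domain $R_{\mathbb S}$.

**Proposition 4.2.** *If $g:H(\psi)\to\bar{\mathcal A}$ is $\Lambda$-linear and $\lambda\wedge g=0$, then $g=0$.*

*Proof.* Take the residue of $\lambda\wedge g$ at $s_j$, where $g$ has no pole. This shows that $g(\cdot)(s_j)$ is a multiple of the nonzero form $\operatorname{Res}_{s_j}\lambda$. By Proposition 4.1, so is $\bar\lambda(\cdot)(s_j)$. Thus $\bar\lambda\wedge g$ vanishes at every $s_j$, and Proposition B.2 gives $\bar\lambda\wedge g=0$.

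The functionals $\lambda$ and $\bar\lambda$ are nonzero, by Proposition 4.1 for $\psi$ and for $\bar\psi$. They kill complementary line bundles over $\mathbb S$, by Corollary 3.6. So $\lambda\wedge\bar\lambda\ne0$, and $g$ can be proportional to both only if $g=0$. ∎

**Corollary 4.3.** *The map $\lambda\otimes\bar\lambda:H(\psi)\otimes_\Lambda H(\bar\psi)\to R_{\mathbb S}$ is injective.*

*Proof.* Suppose first that $\lambda(z)=0$. The map $g=\det(z,\cdot)$ takes values in $\Lambda\subset\bar{\mathcal A}$ and satisfies $\lambda\wedge g=0$. So $z=0$. Thus $\lambda$ is injective, and by conjugation so is $\bar\lambda$.

Now let $z_1\otimes y_1+z_2\otimes y_2$ lie in the kernel. Define $g(z_1)=-\bar\lambda(y_2)$ and $g(z_2)=\bar\lambda(y_1)$. Then $\lambda\wedge g=0$. Hence $g=0$, and so $y_1=y_2=0$. ∎

**Theorem 4.4.** *Let $\mathbf z\in H(\psi_1)\otimes_\Lambda H(\psi_2)$. If its image in $H^1_s(\psi_1\xi)\otimes H^1_s(\psi_2\xi)$ vanishes for infinitely many $\xi$, then $\mathbf z=0$.*

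*Proof.* We may assume that these $\xi$ have orders $p^m>1$, with $m$ of fixed parity. Let $\mathrm{pr}_i$ be the projector of Theorem 2.4 with kernel $\mathcal L_{m+i-1}(\psi_i)$. The coordinates of $(\mathrm{pr}_1\otimes\mathrm{pr}_2)\mathbf z$ are bounded on $\mathbb A$, and they vanish at all these $\xi$.

As $F$ is discretely valued, a nonzero bounded function on $\mathbb A$ has finitely many zeros. Therefore $(\mathrm{pr}_1\otimes\mathrm{pr}_2)\mathbf z=0$.

The two kernels have indices of opposite parity. By Corollary 3.6, either $\lambda\otimes\bar\lambda$ or $\bar\lambda\otimes\lambda$ kills $\mathbf z$. Corollary 4.3 gives $\mathbf z=0$. ∎

## 5. Applications towards the growth number conjecture

We now combine Theorem 4.4 with global duality. Let $E/K$ satisfy (SS), let $K_\infty\notin\{K_{\rm cyc},K_{\rm ac}\}$, and put $\mathcal G=\operatorname{Gal}(K_\infty/K)$ and $V=V_pE$.

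Identify $K_p$ with $F$. By (SS), the formal group of $E$ over $\mathcal O$ is a Lubin–Tate group for $\pi$. Hence, as $G_F$-modules,
$$T_pE\otimes_{\mathbb Z_p}\mathcal O=\mathcal O(\psi_1)\oplus\mathcal O(\psi_2).$$

**Lemma 5.1.** *The local extension of $K_\infty/K$ at $p$ is an extension $L/F$ as in §1.3, and it satisfies (Gen).*

*Proof.* A homomorphism $G_K\to\mathbb Q_p$ is unramified outside $p$. By global reciprocity, its local component at $p$ kills $\pi\in K^\times$. It is therefore of the form $a\log\psi_1+\bar a\log\psi_2$ with $a\in F$.

The element $a$ determines the homomorphism, since the class group is finite. Complex conjugation replaces $a$ by $\bar a$. So $\bar a=\pm a$ occurs only for $K_{\rm cyc}$ and $K_{\rm ac}$. Finally, we may scale $a$ to be a unit. ∎

Thus $\Gamma$ is the decomposition group, of some finite index $d$ in $\mathcal G$. Put $\mathbf H_p=\varprojlim_nH^1(K_n\otimes\mathbb Q_p,T_pE)$. By Shapiro's lemma,
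$$\mathbf H_p\otimes\mathcal O=\big(H(\psi_1)\oplus H(\psi_2)\big)\otimes_\Lambda\mathcal O[[\mathcal G]].$$
We also use that $H^1(K_{n,w},V)=0$ for $w\nmid p$, and that $H^2(K_{n,w},V)=0$ for all finite $w$.

**Lemma 5.2.** *The image of $\mathbf H^1$ in $\mathbf H_p$ has rank at least two over $\mathbb Z_p[[\mathcal G]]$.*

*Proof.* The space $H^1(K_n\otimes\mathbb Q_p,V)$ has dimension $4p^n$. By Poitou–Tate duality, the image of $H^1(G_{K_n,S},V)$ in it is its own orthogonal complement. It therefore has dimension $2p^n$.

The cokernel of $\mathbf H^1\to H^1(G_{K_n,S},T_pE)$ embeds into the $\mathcal G^{p^n}$-invariants of $\mathbf H^2$, which have bounded $\mathbb Z_p$-rank. The rank $e$ in question thus satisfies $ep^n+O(1)\ge2p^n$. ∎

**Theorem 5.3.** *The group $E(K_\infty)$ is finitely generated. If $c$ is the rank of $\mathbf H^2$, then $\operatorname{corank}\operatorname{Sel}_{p^\infty}(E/K_n)=cp^n+O(1)$.*

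*Proof.* By Lemma 5.2, there are two classes in $\mathbf H^1$ whose localizations $(y,\bar y)$ and $(y',\bar y')$ are linearly independent. In particular, all four components are nonzero. Put
$$\mathbf z=y\otimes\bar y'-y'\otimes\bar y.$$
If $\mathbf z=0$, then $y'=fy$ and $\bar y'=f\bar y$ for a single $f\in\operatorname{Frac}\mathcal O[[\mathcal G]]$. This contradicts independence, so $\mathbf z\ne0$.

Let $\sigma$ generate $\mathcal G$, and write $\mathbf z=\sum_{i<d}\mathbf z_i\sigma^i$ with $\mathbf z_i\in H(\psi_1)\otimes_\Lambda H(\psi_2)$. Let $\xi$ be a finite-order character of $\mathcal G$ that is nontrivial on $\Gamma$. The numbers $\xi(\sigma)^{-i}$ with $0\le i<d$ are linearly independent over $F(\xi|_\Gamma)$. By Theorem 4.4, applied to a nonzero $\mathbf z_i$, the image of $\mathbf z$ in $H^1_s(\psi_1\xi)\otimes H^1_s(\psi_2\xi)$ is nonzero for almost all $\xi$.

This image is the determinant of our two global classes in the plane $H^1(F,V\otimes\xi)/H^1_f$. So global classes span that plane for almost all $\xi$. The plane is dual to $H^1_f(F,V\otimes\xi^{-1})$. By the reciprocity law, every Selmer class of $V\otimes\xi^{-1}$ then has trivial localization at $p$.

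Let $\Phi_{p^n}$ be the cyclotomic polynomial. We have shown that, for large $n$, localization at $p$ vanishes on the part of the Selmer group of $V$ over $K_n$ killed by $\Phi_{p^n}(\sigma)$.

If $\operatorname{rank}E(K_n)>\operatorname{rank}E(K_{n-1})$, then $\Phi_{p^n}(\sigma)$ kills some point of infinite order. Such a point has nonzero local Kummer class at each place above $p$. This is impossible for large $n$, so the rank is bounded.

The torsion subgroup of $E(K_\infty)$ is finite. Indeed, its prime-to-$p$ part injects into the $k$-points of the reduction. Its $p$-part is trivial, since $E(F)[p]=0$ and $L/F$ is pro-$p$.

Let $h$ be the order of the torsion subgroup, and let $K_n$ be a layer of maximal rank. Each point of $E(K_\infty)$ differs from its conjugates over $K_n$ by torsion points. So $hE(K_\infty)\subset E(K_n)$, and $E(K_\infty)$ is finitely generated.

Finally, the localization at $p$ of the Selmer group of $V$ over $K_n$ has bounded dimension. By Poitou–Tate duality, its kernel is dual to $H^2(G_{K_n,S},V)$. That space is the $\mathcal G^{p^n}$-coinvariants of $\mathbf H^2$ tensored with $\mathbb Q_p$, and so has dimension $cp^n+O(1)$. ∎

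**Corollary 5.4.** *Let $E/\mathbb Q$ have good supersingular reduction at $p$. Then $E(K_\infty)$ is finitely generated for every $\mathbb Z_p$-extension $K_\infty\ne K_{\rm ac}$ of $K$.*

*Proof.* Since $p\ge5$, we have $a_p(E)=0$. So (SS) holds with $\pi=-p$, and Theorem 5.3 applies if $K_\infty\ne K_{\rm cyc}$. For $K_{\rm cyc}$, use [Kat, Theorem 14.4], which says that $\bigcup_nE(\mathbb Q(\mu_{m^n}))$ is finitely generated for every $m\ge1$. ∎

## Appendix A. An estimate in the field of norms

**Proposition A.1.** *The operator $\gamma-1$ is bijective on $\widehat L^\flat/k((X))$. Its inverse lowers the quotient valuation by at most $\delta$.*

*Proof.* Write $\gamma(X^{-1})=X^{-1}+c_0+c_1X+O(X^2)$. By (B5), $c_0\ne0$, and $(\gamma-1)^pX^{-1}=(\gamma^p-1)X^{-1}$ has valuation $p$. The operator $\gamma-1$ kills constants and raises valuations by at least one. So $c_1=0$ would give valuation at least $p+1$. Hence $c_1\ne0$.

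If $j\not\equiv0,-1\pmod p$, then $(\gamma-1)X^j$ has valuation $j+1$. If $j\equiv-1$, then $\gamma X^{j+1}=X^{j+1}(1+O(X^p))$, and so
$$(\gamma-1)X^j=c_0X^{j+1}+c_1X^{j+2}+O(X^{j+3}).$$
Modulo $k((X^p))$, the operator $\gamma-1$ thus sends each valuation prime to $p$ to the next one. It is therefore bijective on $k((X))/k((X^p))$. More precisely, each $f\in k((X))$ can be written as $f=(\gamma-1)y+f'$, where
$$f'\in k((X^p)),\qquad v^\flat(y)\ge v^\flat(f)-2,\qquad v^\flat(f')\ge v^\flat(f)-1.$$

Now let $f\in k((X^{1/p^n}))$. Apply this decomposition, transported by Frobenius, at the levels $i=n,n-1,\dots,1$ in turn. We get $f\equiv(\gamma-1)\sum y_i$ modulo $k((X))$, with
$$v^\flat(y_i)\ge v^\flat(f)-\frac2{p^i}-\sum_{l>i}\frac1{p^l}\ge v^\flat(f)-\delta.$$
The solution is unique modulo $k((X))$, by bijectivity at each level. The proposition follows on passing to the completion. ∎

## Appendix B. A uniqueness criterion for series with dense poles

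Let $\Pi$ be the set of points $j/\alpha$ and $j/\bar\alpha$, where $j$ is a nonzero integer. We call $|j|_\infty$ the height of such a point. By (3.1), $1/\alpha$ and $1/\bar\alpha$ are a $\mathbb Q_p$-basis of $F$. Since $|n|_p\ge1/|n|_\infty$ for nonzero integers $n$, there is $c>0$ such that
$$|y-y'|\ge\frac c{\operatorname{ht}y+\operatorname{ht}y'}\qquad\text{for distinct }y,y'\in\Pi.\tag{B.1}$$

Let $\mathcal B$ be the space of series
$$f=A(s)+\sum_{y\in\Pi}\sum_{i=1}^d\frac{c_{y,i}}{(s-y)^i},\qquad A\in R_{\mathbb D},\quad c_{y,i}\in F,$$
where $d$ is arbitrary and $|c_{y,i}|=O(\epsilon^{\operatorname{ht}y})$ for some $\epsilon<1$.

**Lemma B.1.** *The space $\mathcal B$ is an $R_{\mathbb D}$-algebra. Termwise expansion at $y\in\Pi$ is a ring homomorphism $\mathcal B\to F((s-y))$. Restriction $\mathcal B\to R_{\mathbb S}$ is injective.*

*Proof.* By (B.1), the partial fraction coefficients of a product of two polar terms grow polynomially in the heights. So does each Taylor coefficient of a polar term at another point of $\Pi$. All the rearrangements involved therefore converge, and the first two assertions follow from the case of finite sums.

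Suppose that $f$ vanishes on $\mathbb S$. Remove from $\mathbb D$ the finitely many open discs of radius $p^{-n}$ that meet $\Pi$. The series converges on the remaining connected affinoid, so it vanishes there. Its Mittag-Leffler part at the hole containing $y$ then vanishes too.

The coefficient of $(s-y)^{-i}$ in that part tends to $c_{y,i}$ as $n\to\infty$, because the other points of $\Pi$ in the hole have heights tending to infinity. So all $c_{y,i}$ vanish, and then $A=0$. ∎

**Proposition B.2.** *Let $f\in\mathcal B$. Suppose that, for every $j\ge1$, the series $f$ has no pole at $s_j=-j/\alpha$ and $f(s_j)=0$. Then $f=0$.*

*Proof.* Fix $i\ge1$ and put $y=i/\alpha$. For large $n$ take $j=p^n-i$, so that $s_j=y-p^n/\alpha$. We claim that the terms of $f$ not attached to $y$ are bounded at $s_j$, uniformly in $n$.

Consider a pole $i'/\alpha$ with $i'\ge1$ and $i'\ne i$. Its distance from $s_j$ is $|p^n+i'-i|_p$. If $i'\not\equiv i\pmod{p^n}$, this equals $|i'-i|_p\ge1/(i+i')$. Otherwise $i'>p^n$, and the distance is at least $1/(2i')$. A pole $i'/\bar\alpha$ is at distance $\gg1/|i'|_\infty$ from the whole line $\mathbb Q_p/\alpha$. The claim now follows from the decay of the coefficients.

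As $f(s_j)=0$, the polar part of $f$ at $y$ stays bounded along a sequence tending to $y$. It is therefore zero, and $f$ has no pole on the line $\mathbb Q_p/\alpha$.

Consequently $f$ is analytic on a connected affinoid, obtained from $\mathbb D$ by removing small discs around $\mathbb Z_p/\bar\alpha$, that contains a neighbourhood of $1/\alpha$. This affinoid contains infinitely many $s_j$. Hence $f=0$. ∎
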